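\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\dist}{\operatorname{dist}}

\title[Undecidability in hyperbolic manifold groups]{Undecidability of surjectivity and membership in hyperbolic manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an arithmetic real hyperbolic manifold of dimension at least $4$, compact or not, other than a trialitarian $7$-manifold. We prove that no algorithm decides whether a homomorphism from a free group to $\pi_1(M)$ is surjective, and that $\pi_1(M)$ has a finitely generated subgroup with unsolvable membership problem. The bound on the dimension is sharp. We also construct a torsion-free hyperbolic group $P$ for which the existence of an epimorphism from a given hyperbolic group onto $P$ is undecidable.
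\end{abstract}

\maketitle

\section{Introduction}

In the direct product of two free groups of rank $2$, one can decide neither membership in finitely generated subgroups \cite{Mihailova} nor whether a given finite set generates the whole group (see \cite{Miller}). The Rips construction produces hyperbolic groups, built for the purpose, with the same behaviour \cite{Rips,BMS}. Recently, Tsouvalas \cite{Tsouvalas} showed that the existence of an epimorphism onto $Q^m$ is undecidable whenever $m\geq 2$ and $Q$ is a torsion-free hyperbolic group with a non-abelian free quotient. For fundamental groups of hyperbolic manifolds of dimension at most $3$, on the other hand, membership and generation are decidable; see \cite{FW}. In higher dimensions these groups can be incoherent \cite{BM,KPV}, and the arithmetic ones are never subgroup separable, by work of Sun \cite{Sun1,Sun2} and Bogachev--Slavich--Sun \cite{BSS}. This rules out the usual algorithm based on finite quotients, but not other algorithms. To our knowledge, no lattice in $\Isom(\HH^4)$ was known to have unsolvable membership problem.

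In this article, we show that both problems become undecidable in dimension $4$. Call an arithmetic lattice in $\Isom(\HH^d)$ \emph{classical} if it is defined by a quadratic form over a totally real field, or by a skew-Hermitian form over a quaternion algebra over such a field. For $d\geq 4$, every arithmetic lattice is classical except for the trialitarian lattices in dimension $7$; see \cite[Ch.~6]{VS}. We write $\NN=\{0,1,2,\ldots\}$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $\Isom(\HH^d)$. Suppose there is a totally geodesic subspace $X\subset\HH^d$ of dimension at least $4$, possibly $X=\HH^d$, on which $\Stab_\Gamma(X)$ acts as a classical arithmetic lattice. Then there are finitely generated subgroups $H,B$ of $\Gamma$ and an element $a\in\Gamma$ with the following properties:
\begin{enumerate}
\item for every $n\in\NN$, the group
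$$\Gamma_n:=\big\langle a^{-n}Ha^{n},B\big\rangle$$
either equals $\Gamma$ or has infinite index in $\Gamma$;
\item the set $\{n\in\NN:\Gamma_n=\Gamma\}$ is recursively enumerable but not recursive;
\item the membership problem for $H$ in $\Gamma$ is unsolvable.
\end{enumerate}
\end{theorem}

Together with the algorithm of \cite{FW}, this gives the following corollary.

\begin{corollary}\label{dichotomy}
For an arithmetic hyperbolic manifold $M$ which is not trialitarian, the following are equivalent:
\begin{enumerate}
\item $\dim M\leq 3$;
\item there is an algorithm deciding whether a homomorphism from a finitely generated free group to $\pi_1(M)$ is surjective;
\item every finitely generated subgroup of $\pi_1(M)$ has solvable membership problem.
\end{enumerate}
\end{corollary}

Theorem \ref{main} applies, for instance, to $\mathsf{PO}(4,1;\ZZ)$, where it also shows that one cannot decide whether a finite set generates a subgroup of finite index. It applies to the non-arithmetic manifolds of Gromov--Piatetski-Shapiro \cite{GPS} of dimension at least $5$, since these contain arithmetic hypersurfaces. In all cases, the distortion of $H$ exceeds every recursive bound. Moreover, every lattice in $\mathsf{Sp}(k,1)$, $k\geq 2$, has a finitely generated subgroup with unsolvable membership problem. Indeed, such a lattice is arithmetic \cite{GS}, so it contains a torsion-free arithmetic lattice of $\mathsf{Sp}(1,1)\cong\mathsf{Spin}(4,1)$.

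Our second result concerns the existence of epimorphisms. It shows that the direct products in \cite{Tsouvalas} can be replaced by a single hyperbolic group.

\begin{theorem}\label{target}
There exist a torsion-free $C'(\frac16)$ group $P$ and a recursive sequence $(\Delta_n)_{n\in\NN}$ of finite $C'(\frac16)$ presentations of torsion-free groups such that the set
$$\big\{n\in\NN:\Delta_n \text{ maps onto } P\big\}$$
is recursively enumerable but not recursive.
\end{theorem}

We do not know whether $P$ can be the fundamental group of a closed hyperbolic manifold, or whether Theorem \ref{main} holds for trialitarian lattices.

The proof of Theorem \ref{main} uses neither $F_2\times F_2$, which $\Gamma$ cannot contain, nor the Rips construction. We glue together infinite cyclic covers of a totally geodesic $3$-manifold, taken along different fibrations. The height in such a cover stores an integer, and changing the fibration multiplies this integer by a rational number. This is enough to run a counter machine.

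The rescaling effect is the spirality of Rubinstein--Wang \cite{RW} and Liu \cite{Liu}, on which Sun's non-separable subgroups \cite{Sun1,Sun2} are based. Kazachkov \cite{Kaz} recently proved undecidability of membership in certain right-angled Artin groups by encoding a graph on the integers in a subgroup and testing conjugates of a single element. Corollary \ref{subgroup} follows that scheme, with a fibre group in place of the element. The subgroup $B$ is obtained by ping-pong in the manner of Margulis--Soifer \cite{MS}.

\section{A construction with fibred groups}\label{construction}

A permutation $f$ of $\ZZ$ is \emph{piecewise affine} if, for some $M\geq 2$, it is affine with positive slope on each residue class modulo $M$. The next lemma combines Conway's encoding of counter machines \cite{Conway} with a depth-first traversal of the configuration graph, as in \cite{Sipser}.

\begin{lemma}\label{permutation}
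There is a piecewise affine permutation $f$ of $\ZZ$ such that every $n\in\NN$ has infinite orbit, and the set $S$ of all $n\in \NN$ in the orbit of $0$ is recursively enumerable but not recursive.
\end{lemma}

\begin{proof}
Fix a deterministic counter machine with unsolvable halting problem which empties its counters before halting \cite{Minsky}. Assign distinct primes to its counters and to its non-halting states. Encode a configuration by the product of the counter primes, raised to the values of the counters, and the prime of the state, if it has one. One step multiplies the code by a positive rational number which depends only on the set of assigned primes dividing it. This rule defines a map $g$ from $\ZZ\smallsetminus\{0\}$ to itself, where we put $g(x)=x$ unless exactly one state prime divides $x$. The halting configuration has code $1$, and $g(1)=1$.

Choose a further prime $p$ and declare $pg(x)$ to be the \emph{parent} of $x$. Passing to the parent raises the $p$-adic valuation by one. We therefore obtain a forest on $\ZZ\smallsetminus\{0\}$ whose components are infinite and in which every vertex has finitely many descendants. A code lies in the component of $1$ if and only if the machine halts when started there.

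Order the children $y$ of each vertex by the value of $g(y)/y$. For $x\neq 0$ set
\begin{align*}
f(2x)&=\begin{cases}2y&\text{if $y$ is the first child of $x$,}\\ 2x+1&\text{if $x$ has no children,}\end{cases}\\
f(2x+1)&=\begin{cases}2y&\text{if $y$ is the next sibling of $x$,}\\ 2pg(x)+1&\text{if $x$ has no next sibling.}\end{cases}
\end{align*}
This is a permutation of $\ZZ\smallsetminus\{0,1\}$. By induction on the number of descendants, the orbit of $2x$ visits $2y$ and $2y+1$ for all descendants $y$ of $x$, and then reaches $2x+1$. Hence the orbits are exactly the sets $\{2x,2x+1:x\in\mathcal C\}$, where $\mathcal C$ is a component.

Which case applies, and the ratio of the new vertex to $x$, depend only on the residue of $x$ modulo a fixed integer. Thus $f$ is given by piecewise affine formulas, which we also use at $0$ and $1$. The extension is a permutation of $\ZZ$, since finitely many arithmetic progressions which partition $\ZZ$ up to a finite set do so exactly. Finally, replace $f$ by $n\mapsto f(n+2)-2$.
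\end{proof}

Let $V$ be a finitely generated group with subgroups $E_0,E_1$. We call $(V;E_0,E_1)$ \emph{flexible} if there are epimorphisms $\eta_i:E_i\rightarrow\ZZ$ and a non-empty open interval $J\subset\QQ_{>0}$ such that, for every $r\in J$, some homomorphism $\chi_r:V\rightarrow\QQ$ with finitely generated kernel satisfies
$$\chi_r|_{E_0}=r\eta_0,\qquad \chi_r|_{E_1}=\eta_1.$$
Take copies $V_j$, $j\in\ZZ$, of $V=V_0$ and form the iterated amalgam
$$K:=\cdots\ast_{E_1}V_{-1}\ast_{E_0}V_0\ast_{E_1}V_1\ast_{E_0}V_2\ast_{E_1}\cdots.$$
Here $V_{j-1}$ and $V_j$ are glued by the identity along their copies of $E_{\bar\jmath}$, where $\bar\jmath\in\{0,1\}$ is the parity of $j$. Fix $m\geq 1$. In the semidirect product $K\rtimes\langle t\rangle$, let conjugation by $t$ be the shift $V_j\rightarrow V_{j+2m}$.

\begin{proposition}\label{action}
Let $(V;E_0,E_1)$ be flexible and let $f$ be a piecewise affine permutation. There are a right action of $K\rtimes\langle t\rangle$ on a set, a point $o$ with finitely generated stabilizer, and an element $a\in E_0$ such that, for every $n\in\ZZ$:
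\begin{enumerate}
\item $oa^n\in o\langle t\rangle$ if and only if $n$ lies in the $f$-orbit of $0$;
\item if the $f$-orbit of $n$ is infinite, then so is $oa^n\langle t\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{block} of slope $r\in J$ is a copy of the cyclic group $\chi_r(V)\subset\QQ$, on which $V$ acts by translations. Its point stabilizers are finitely generated. Its $E_0$-orbits are the cosets of $r\ZZ$, and its $E_1$-orbits are the cosets of $\ZZ$.

A \emph{$0$-track} is an $E_0$-orbit with a parametrization $n\mapsto x+rn$, and a \emph{$1$-track} is an $E_1$-orbit with a parametrization $n\mapsto x+n$. On every $i$-track, an element $e\in E_i$ adds $\eta_i(e)$ to the parameter. Matching parameters therefore gives an $E_i$-equivariant bijection between any two $i$-tracks. We call this a \emph{gluing}.

A \emph{circuit} is a finite collection of blocks, placed in an even number of layers $0,1,2,\ldots$, together with some gluings from $\bar\jmath$-tracks in layer $j-1$ to $\bar\jmath$-tracks in layer $j$. No $E_0$-orbit or $E_1$-orbit may be used twice. Certain disjoint $0$-tracks in the first layer are called inputs, and certain disjoint $0$-tracks in the last layer are called outputs. A point of an input travels from layer to layer by the gluings, as long as these are defined. Circuits are composed by gluing outputs to inputs.

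\begin{claim}\label{circuit}
There is a circuit with one input and one output which sends every $n\in\ZZ$ to $f(n)$, and whose number of layers is divisible by $2m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{circuit}]
Call $q$ \emph{admissible} if it is the denominator, in lowest terms, of an element of $J$. Every integer $M\geq 2$ divides an admissible number, since for large $k$ the interval $J$ contains a fraction $p/M^k$ with $p\equiv 1\pmod M$.

We use four circuits with two layers. Unless stated otherwise, an input or output in a block of slope $r$ is the track $n\mapsto rn$. Each gluing in this list is the identity on the relevant coset of $\ZZ$ in $\QQ$.
\begin{enumerate}
\item[(a)] \emph{Translation.} Take two blocks of slope $r$ and glue them along all cosets of $\ZZ$. With output $n\mapsto r(n-b)$, $b\in\ZZ$, this circuit sends $n$ to $n+b$. The case $b=0$ allows us to lengthen any circuit.
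\item[(b)] \emph{Scaling.} Glue a block of slope $r$ to one of slope $r'$ along $\ZZ$. This sends $n$ to $(r/r')n$ whenever $rn\in\ZZ\cap r'\ZZ$. The ratios $r/r'$ include all rationals close to $1$, so they generate $\QQ_{>0}$. By composition, for every $\rho\in\QQ_{>0}$ some circuit sends $n$ to $\rho n$ for all multiples $n$ of a suitable positive integer.
\item[(c)] \emph{Sorting modulo $q$.} Let $r\in J$ have denominator $q$. Place one block of slope $r$ in the first layer and $q$ such blocks in the second. For $0\leq i<q$, glue the first block to the $i$-th of these along $ri+\ZZ$. Since $rn\in ri+\ZZ$ exactly when $n\equiv i\pmod q$, an integer $n\equiv i$ arrives as $n$ on the $i$-th output.
\item[(d)] \emph{Merging modulo $q$.} Exchange the two layers in (c). An integer $n\equiv i\pmod q$ on the $i$-th input arrives as $n$ on the single output.
\end{enumerate}

Choose an admissible $q$ so divisible that $f$ is affine on each class $i+q\ZZ$, with slope $\rho_i$ say, and that scaling by each of the finitely many slopes of $f$ is available on $q\ZZ$. Sort modulo $q$. On the $i$-th branch, subtract $i$, scale by $\rho_i$ and add $f(i)$. Lengthen the branches until they have equal length. An integer $n\in i+q\ZZ$ now arrives as $f(n)$ at the end of the $i$-th branch.

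The progressions $f(i+q\ZZ)$ partition $\ZZ$. Choose an admissible $q'$ such that each of them is a union of residue classes modulo $q'$, and sort every branch modulo $q'$. Each class $k+q'\ZZ$ belongs to exactly one branch. Glue the $k$-th output of that branch to the $k$-th input of a single merging circuit. Lengthening the result proves the claim.
\end{proof}

Let the circuit of Claim \ref{circuit} have $2mL$ layers, and glue its output to its input. For $j\in\ZZ/2m\ZZ$, let $\Omega_j$ be the disjoint union of the blocks in the layers congruent to $j$. The gluings form $E_{\bar\jmath}$-equivariant partial bijections $\Omega_{j-1}\rightarrow\Omega_j$, which we complete as follows. If an $E_{\bar\jmath}$-orbit $T$ in one of these two sets is unmatched, add the induced $V$-set $T\times_{E_{\bar\jmath}}V$ to the other, and match $T$ with its canonical copy. Repeating this indefinitely gives equivariant bijections $\Omega_{j-1}\rightarrow\Omega_j$.

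For $j\in\ZZ$, let $\beta_j:\Omega_0\rightarrow\Omega_j$ be the composite of $j$ successive bijections, using inverses if $j<0$. If $v_j\in V_j$ is the copy of $v\in V$, put
$$x\cdot v_j:=\beta_j^{-1}\big(\beta_j(x)\cdot v\big),\qquad x\cdot t:=\beta_{2m}(x)\qquad (x\in\Omega_0).$$
Equivariance gives the relations of $K$, and the identity $\beta_{j+2m}=\beta_j\circ\beta_{2m}$ gives $tv_jt^{-1}=v_{j+2m}$. Thus $K\rtimes\langle t\rangle$ acts on $\Omega_0$. Let $o$ be the point of the input with parameter $0$.

The group $K\rtimes\langle t\rangle$ is the fundamental group of a cycle of $2m$ copies of $V$. By Bass--Serre theory, the stabilizer of $o$ is the fundamental group, based at $o$, of a graph of groups with a vertex for each $V$-orbit in $\bigsqcup\Omega_j$ and an edge for each matched pair of orbits. Its vertex and edge groups are the point stabilizers. The added $V$-orbits form trees attached to the original finite graph. In these trees, each vertex group equals the group of the edge leading back towards the finite graph, so the trees do not change the fundamental group. The stabilizer of $o$ is therefore finitely generated.

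Choose $a\in E_0$ with $\eta_0(a)=1$. Then $oa^n$ is the point of the input with parameter $n$, and
$$oa^nt^L=oa^{f(n)}.$$
For $0<i<L$, the point $oa^nt^i$ lies in layer $2mi$, hence not on the input. Since $f$ is a permutation, (1) and (2) follow.
\end{proof}

Now let $N$ be a finitely generated group on which $t$ acts by an automorphism, and set
$$G:=(K\ast N)\rtimes\langle t\rangle.$$
An element $wt^s\in G$, with $w\in K\ast N$, is \emph{framed} if $w\neq 1$ and the normal form of $w$ begins and ends with a syllable from $K$. Let $S$ be the set of Lemma \ref{permutation}.

\begin{corollary}\label{subgroup}
If $(V;E_0,E_1)$ is flexible, there are a finitely generated subgroup $H$ of $G$ and an element $a\in G$ such that, for $n\in\NN$, the group $H_n:=a^{-n}Ha^n$ satisfies:
\begin{enumerate}
\item if $n\in S$, then $H_n$ contains $N$;
\item if $n\notin S$, then every non-trivial element of $H_n$ is framed.
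\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{action} to the permutation of Lemma \ref{permutation}, and put $H:=\langle\Stab(o),N\rangle$. The kernel of the retraction $G\rightarrow K\rtimes\langle t\rangle$ is the free product of the groups $pNp^{-1}$, $p\in K$. The group $K\rtimes\langle t\rangle$ permutes these factors as it permutes the left cosets of $\langle t\rangle$. Hence
\begin{equation}\label{Hn}
H_n=\big\langle pNp^{-1}:p\in K,\ oa^np\in o\langle t\rangle\big\rangle\rtimes\Stab(oa^n).
\end{equation}
The index $p=1$ occurs in (\ref{Hn}) exactly when $n\in S$. This proves (1).

Let $n\notin S$ and $1\neq wt^s\in H_n$. By Proposition \ref{action}(2), $\Stab(oa^n)\cap\langle t\rangle$ is trivial, so $w\neq 1$. Write $w=k_0u_1k_1\cdots u_lk_l$ with $1\neq u_i\in N$, $k_i\in K$, and $k_i\neq 1$ for $0<i<l$. With $p_i:=k_0\cdots k_{i-1}$, the component of $wt^s$ in the kernel of the retraction is the reduced product
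$$(p_1u_1p_1^{-1})\cdots(p_lu_lp_l^{-1}).$$
If $l\geq1$, then (\ref{Hn}) forces $k_0=p_1\neq 1$. Thus $w$ always begins with a syllable from $K$. Applying this to the inverse of $wt^s$ shows that $w$ also ends with one.
\end{proof}

\section{Proof of the Theorems}

We first find the groups of Section \ref{construction} inside a lattice. Identify $\HH^d$ with the set of negative lines in $\RR^{d,1}$. A bar denotes closure in $\HH^d\cup\partial\HH^d$. For a totally geodesic subspace $Z$, let $\pi_Z$ be the nearest point projection, which extends continuously to the boundary. For a positive definite subspace $W\subset\RR^{d,1}$, let $\HH_W$ be the set of negative lines in $W^\perp$, and let $\sigma_W$ be the involution which is $-1$ on $W$ and $1$ on $W^\perp$.

Fix a classical lattice. Put $c=1$ if it is defined by a quadratic form, and $c=2$ if it is defined by a skew-Hermitian form over a quaternion division algebra. A $k$-dimensional subspace of the space carrying the form determines a $ck$-dimensional subspace of $\RR^{d,1}$, which we call \emph{rational}. We use the following standard facts; see \cite{VS}.
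\begin{enumerate}
\item[(R1)] Rational subspaces are dense among the subspaces of any dimension divisible by $c$. They are closed under sums, orthogonal complements and integral isometries.
\item[(R2)] Let $W$ be rational and positive definite. Then $\sigma_W$ commensurates the lattice. If $\dim\HH_W\geq 2$, the elements of the lattice which fix $W$ pointwise act on $\HH_W$ as a classical lattice. If the defining form is anisotropic on $W^\perp$, these elements act cocompactly on $\HH_W$, whatever its dimension.
\end{enumerate}
In particular, in Theorem \ref{main} we may shrink $X$ so that $\dim X=3+c$.

\begin{lemma}\label{configuration}
A classical lattice in $\Isom(\HH^{3+c})$ has a torsion-free subgroup $\Lambda$ of finite index for which there are involutions $\sigma_0,\sigma_1$ normalizing $\Lambda$, three-dimensional subspaces $Y,Y_\ast$, and a geodesic $\ell\subset Y_\ast$, affinely identified with $\RR$, such that:
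\begin{enumerate}
\item $\Stab_\Lambda(Y)$ and $\Stab_\Lambda(Y_\ast)$ act cocompactly on $Y$ and $Y_\ast$;
\item $\sigma_i$ preserves $Y_\ast$ and acts on $\ell$ as the reflection in $i$, and $\sigma_1\sigma_0\in\Lambda$;
\item $\overline{Y}\cap\overline{Y_\ast}=\emptyset$ and $\pi_\ell(\overline Y)\subset(-\frac12,\frac32)$;
\item $A_i:=Y\cap\sigma_iY$ has dimension $3-c$, and some subgroup of $\Stab_\Lambda(Y)$ commutes with $\sigma_i$ and acts cocompactly on $A_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a positive definite $c$-dimensional subspace \emph{good} if it is rational and its orthogonal complement is anisotropic. We first check that good subspaces are dense among the positive definite $c$-dimensional subspaces.

The whole form is anisotropic unless it is a quadratic form over $\QQ$. In that case, by Meyer's theorem, it is $\langle1,-1\rangle\perp q$ with $q$ a positive definite ternary form. By Hilbert reciprocity, $q$ is anisotropic over some $\QQ_p$. With $\delta=\det q$, our form is $(q\perp\langle\delta\rangle)\perp\langle-\delta\rangle$. Over $\QQ_p$, the first summand is similar to the norm form of the quaternion division algebra. By Witt cancellation, $w^\perp$ is anisotropic whenever the value of the form at $w$ lies in $-\delta(\QQ_p^\times)^2$. Such rational vectors $w$ are dense in $\RR^{4,1}$, by weak approximation.

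Choose a good subspace $W_\ast$ and put $Y_\ast:=\HH_{W_\ast}$. Choose a rational, positive definite, $c$-dimensional subspace $W_0\subset W_\ast^\perp$ and put $\sigma_0:=\sigma_{W_0}$. Since $\sigma_0$ is an involution in the commensurator, it normalizes a torsion-free finite-index subgroup $\Lambda$ consisting of integral isometries.

The fixed set $F$ of $\sigma_0$ in $Y_\ast$ is a plane or a geodesic. Take a loxodromic element of $\Lambda$ which fixes $W_\ast$ pointwise and has no fixed point in $\overline F$. A high power $\gamma$ of it satisfies $\overline F\cap\gamma\overline F=\emptyset$. Put $W_1:=\gamma W_0$ and $\sigma_1:=\gamma\sigma_0\gamma^{-1}$, and let $\ell$ be the common perpendicular of $F$ and $\gamma F$. As $\sigma_1\sigma_0=\gamma(\sigma_0\gamma^{-1}\sigma_0)\in\Lambda$, (2) holds.

Let $\Pi$ be the linear span of $\ell$, choose $0\neq w_\ast\in W_\ast$, and write
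$$\RR^{3+c,1}=(\Pi\oplus\RR w_\ast)\perp U,\qquad \dim U=c+1.$$
The first summand defines a hyperbolic plane containing $\ell$. Since $\sigma_i$ reverses $\ell$, we have $W_i=\RR w_i\oplus U_i$ with $w_i\in\Pi$ and $U_i\subset U$. In the hyperbolic plane, $w_i$ is normal to the line perpendicular to $\ell$ at $i$.

Let $\lambda$ be a line in this plane whose endpoints lie on the same side of $\ell$ and project to $-\frac14$ and $\frac54$. Let $w\in\Pi\oplus\RR w_\ast$ be normal to $\lambda$. As $\lambda$ crosses both perpendiculars, $w$ and $w_i$ span a positive definite $2$-plane. Put $W:=\RR w\oplus U'$, where $U'\subset U$ has dimension $c-1$ and meets $U_0$ and $U_1$ trivially. Then $W+W_i$ is positive definite of dimension $2c$. Projection to the hyperbolic plane sends $\overline{\HH_W}$ into $\overline\lambda$ and $\overline{Y_\ast}$ into $\overline\ell$, so $Y:=\HH_W$ satisfies (3).

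These conditions on $W$ are open. After a small perturbation, we may also assume that $W$ is good and $W\cap W_i^\perp=0$ for $i=0,1$. Then $W$ projects onto $W_i$, so $W+\sigma_iW=W+W_i$ and $A_i=\HH_{W+W_i}$. Elements fixing $W+W_i$ pointwise preserve $Y$ and commute with $\sigma_i$. Now (1) and (4) follow from (R2).
\end{proof}

Fix such a configuration. For $j\in\ZZ$, let $\delta_j$ be the element of the infinite dihedral group $\langle\sigma_0,\sigma_1\rangle$ taking $[0,1]\subset\ell$ to $[j,j+1]$. Put $Y_j:=\delta_jY$, so that $Y_{-1}=\sigma_0Y$ and $Y_1=\sigma_1Y$. By (3), $\overline{Y_i}\cap\overline{Y_j}=\emptyset$ when $|i-j|\geq2$. In particular, $\overline{A_0}\cap\overline{A_1}=\emptyset$.

Let $A_2$ be a point of $Y$, and write $\mathcal N_C$ for closed $C$-neighbourhoods. There is $C>0$ such that
\begin{equation}\label{projections}
\begin{gathered}
\pi_Y(Y_{-1})\subset\mathcal N_C(A_0),\qquad \pi_Y(Y_{1})\subset\mathcal N_C(A_1),\\
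\pi_Y\Big(Y_\ast\cup\bigcup_{|j|\geq2}Y_j\Big)\subset\mathcal N_C(A_2),\qquad \pi_{Y_\ast}\Big(\bigcup_{j\in\ZZ}Y_j\Big)\subset\mathcal N_C(\ell).
\end{gathered}
\end{equation}
Indeed, if two subspaces intersect, the projection of one onto the other lies within bounded distance of the intersection. This gives the first line. The set $\overline{Y_\ast}\cup\bigcup_{|j|\geq2}\overline{Y_j}$ is compact, because the $\overline{Y_j}$ accumulate only at the endpoints of $\ell$. It misses $\overline Y$, so its projection to $Y$ is compact. Likewise $\pi_{Y_\ast}(\overline Y)$ is compact, and each $\delta_j$ preserves $Y_\ast$ and $\ell$.

Fix a constant $D$ with the following standard property: if $Z$ is a totally geodesic subspace and $\dist(\pi_Z(x),\pi_Z(y))>D$, then the segment $[x,y]$ meets $\mathcal N_1(Z)$. Put $R:=2C+D+1$.

Both stabilizers in Lemma \ref{configuration}(1) are fundamental groups of closed hyperbolic $3$-manifolds. We need the following facts about such groups.
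\begin{enumerate}
\item[(F1)] Some finite-index subgroup has a non-zero homomorphism to $\QQ$ with finitely generated kernel \cite{Agol}. We call such classes \emph{fibred}. They restrict to fibred classes on finite-index subgroups, and form an open subset of rational cohomology \cite{Tischler}.
\item[(F2)] Every quasiconvex subgroup is a retract of a finite-index subgroup \cite{Agol,HW}; see also \cite{AFW}. Consequently, double cosets of quasiconvex subgroups are closed in the profinite topology \cite{Minasyan}.
\item[(F3)] Two quasiconvex subgroups with trivial intersection have finite-index subgroups which generate their free product, and this product is quasiconvex \cite{Gitik}.
\end{enumerate}

\begin{lemma}\label{covers}
With the notation above, the following hold.
\begin{enumerate}
\item There is a flexible triple $(V;E_0,E_1)$ such that $V\subset\Stab_\Lambda(Y)$, the group $E_i$ commutes with $\sigma_i$ for $i=0,1$, and, with $E_2:=\{1\}$,
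$$\dist(A_i,gA_k)>R\quad\text{for all } i,k\in\{0,1,2\} \text{ and } g\in V\smallsetminus E_iE_k.$$
\item There are $m\geq1$ and a finitely generated subgroup $N\subset\Stab_\Lambda(Y_\ast)$, normalized by $t:=(\sigma_1\sigma_0)^m$ and with limit set $\partial Y_\ast$, such that $\dist(\ell,g\ell)>R$ for all $g\in N\smallsetminus\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two groups in Lemma \ref{configuration}(4) are quasiconvex and intersect trivially. By (F3) and (F2), they have finite-index subgroups $E_0',E_1'$ such that $E_0'\ast E_1'$ is a retract of a finite-index subgroup $V'\subset\Stab_\Lambda(Y)$. Composing the retraction with the natural map to the direct product gives
$$\rho=(\rho_0,\rho_1):V'\rightarrow E_0'\times E_1'.$$

Put $E_2':=\{1\}$. By cocompactness, the elements $g\in V'$ with $\dist(A_i,gA_k)\leq R$ form finitely many double cosets $E_i'gE_k'$. By (F2), a finite-index subgroup $V''\subset V'$ avoids all those which do not contain $1$. By (F1), we may assume that $V''$ has a fibred class. Put
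$$E_i:=E_i'\cap V'',\qquad V:=V''\cap\rho^{-1}(E_0\times E_1).$$
Applying $\rho$ shows that $V\cap E_i'E_k'=E_iE_k$. This proves the distance estimate.

Each of $E_0,E_1$ is infinite cyclic or a closed hyperbolic surface group, so it maps onto $\ZZ$. Each is also a retract of $V$. By openness, $V$ therefore has a fibred class $\chi$ which is non-zero on both. After rescaling, $\chi|_{E_0}=r_0\eta_0$ and $\chi|_{E_1}=\eta_1$, where $r_0>0$ and the $\eta_i$ are epimorphisms onto $\ZZ$. For rational $r$ near $r_0$, the class
$$\chi_r:=\chi+(r-r_0)\,\eta_0\circ\rho_0$$
is fibred and has the required restrictions.

(2) By (F2) and (F1), some finite-index subgroup of $\Stab_\Lambda(Y_\ast)$ has both a fibred class and a class which is non-zero on a power $t=(\sigma_1\sigma_0)^m$. By openness, it has a fibred class which is non-zero on $t$. Let $N'$ be its kernel. The elements $g\in N'\rtimes\langle t\rangle$ with $\dist(\ell,g\ell)\leq R$ form finitely many double cosets of $\langle t\rangle$. Each meets $N'$ in a single $\langle t\rangle$-conjugacy class. As $N'$ is finitely generated and residually finite, it has a characteristic finite-index subgroup $N$ avoiding the non-trivial classes among these. Since $N$ is a non-trivial normal subgroup of a lattice in $\Isom(Y_\ast)$, its limit set is $\partial Y_\ast$.
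\end{proof}

Form $G=(K\ast N)\rtimes\langle t\rangle$ from these data, as in Section \ref{construction}. We have $\delta_j=\delta_{j-1}\sigma_{\bar\jmath}$ and $\delta_{j+2m}=t\delta_j$, and $\sigma_{\bar\jmath}$ commutes with $E_{\bar\jmath}$. Hence there is a homomorphism $G\rightarrow\Lambda$ which is the inclusion on $N\rtimes\langle t\rangle$ and sends $v_j\in V_j$ to $\delta_jv\delta_j^{-1}$. We let $G$ act through this homomorphism, and set
$$O:=\big\{x:\dist(\pi_{Y_\ast}(x),\ell)>C+D+1\big\}.$$
The next lemma is a combination argument of a familiar type; compare \cite{Gitik,BC}.

\begin{lemma}\label{displacement}
If $h\in G$ is framed, then $hO\cap O=\emptyset$.
\end{lemma}

\begin{proof}
As $tO=O$, we may assume that $h\in K\ast N$. Put $V_\ast:=N$. For distinct $i,j\in\ZZ\cup\{\ast\}$, let $E_{i,j}$ be the edge group between $V_i$ and $V_j$ if $i,j$ are consecutive integers, and the trivial group otherwise. By (\ref{projections}) and Lemma \ref{covers}, transported by $\delta_j$ when $j\in\ZZ$,
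\begin{equation}\label{far}
\dist\big(\pi_{Y_j}(Y_i),g\,\pi_{Y_j}(Y_k)\big)>D+1\quad\text{whenever } i,k\neq j \text{ and } g\in V_j\smallsetminus E_{i,j}E_{j,k}.
\end{equation}

Express each $K$-syllable of $h$ as a product of as few elements of $\bigcup_{j\in\ZZ}V_j$ as possible. This gives $h=g_1\cdots g_l$ with $g_i\in V_{j_i}$. Put $j_0=j_{l+1}=\ast$. Since $h$ is framed, consecutive indices among $j_0,\ldots,j_{l+1}$ are distinct. Moreover, $g_i\notin E_{j_{i-1},j_i}E_{j_i,j_{i+1}}$, since otherwise $g_i$ would be trivial or could be absorbed into its neighbours.

Let $x\in O$ and $y:=hx$. Define
$$Z_0:=Y_\ast,\qquad Z_i:=g_1\cdots g_{i-1}Y_{j_i}\quad(1\leq i\leq l+1),\qquad Z_{l+2}:=\{y\}.$$
Then
\begin{equation}\label{chain}
\dist\big(\pi_{Z_i}(Z_{i-1}),\pi_{Z_i}(Z_{i+1})\big)>D+1\qquad(1\leq i\leq l+1).
\end{equation}
For $i\leq l$, this is a translate of (\ref{far}). For $i=l+1$, it follows from (\ref{projections}) and the definition of $O$.

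We show by downward induction that $\pi_{Z_i}(y)\in\mathcal N_1(\pi_{Z_i}(Z_{i+1}))$ for $0\leq i\leq l+1$. This is clear for $i=l+1$. Assume it holds for some $i\geq1$, and put $y':=\pi_{Z_{i-1}}(y)$. By (\ref{chain}), the projections of $y$ and $y'$ to $Z_i$ are more than $D$ apart. So some point of $[y,y']$ lies within distance $1$ of $Z_i$. This point projects to $y'$ in $Z_{i-1}$. As projections are $1$-Lipschitz, $y'\in\mathcal N_1(\pi_{Z_{i-1}}(Z_i))$, which completes the induction.

For $i=0$ we obtain $\pi_{Y_\ast}(y)\in\mathcal N_{C+1}(\ell)$. Hence $y\notin O$.
\end{proof}

\subsection{Undecidability in lattices}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\dim X=3+c$. A torsion-free finite-index subgroup of $\Stab_\Gamma(X)$ acts faithfully on $X$. We apply the preceding construction to it, so that $\Lambda\subset\Gamma$. Define $O\subset\HH^d$ by the same formula as before. It is the preimage of $O\cap X$ under the $\Lambda$-equivariant map $\pi_X$, so Lemma \ref{displacement} still holds.

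Let $H$, $H_n$ and $a$ now denote the images in $\Gamma$ of the objects in Corollary \ref{subgroup}. Thus $N\subset H_n$ if $n\in S$, while
\begin{equation}\label{moves}
hO\cap O=\emptyset\quad\text{for all } h\in H_n\smallsetminus\{1\},\quad\text{if } n\notin S.
\end{equation}

Let $\gamma_1,\ldots,\gamma_s$ generate $\Gamma$. Write $u^+$ and $u^-$ for the attracting and repelling points of a loxodromic element $u$. The pairs $(u^+,u^-)$ with $u\in N$ are dense in $\partial Y_\ast\times\partial Y_\ast$. We can therefore choose loxodromic elements $u_i,v_i\in N$ such that $\gamma_iv_i^-\neq u_i^-$ and the $2s$ points $u_i^+,v_i^+$ are distinct and are not endpoints of $\ell$.

Every point of $\partial Y_\ast\smallsetminus\partial\ell$ has a half-space neighbourhood contained in $O$. Choose such neighbourhoods $O_i^+$ of $u_i^+$ and $O_i^-$ of $v_i^+$, and one more half-space $O_0\subset O$, all pairwise disjoint. For large $k$, the element
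$$b_i:=u_i^k\gamma_iv_i^{-k}$$
maps the complement of $O_i^-$ into $O_i^+$. Fix such a $k$ and put $B:=\langle b_1,\ldots,b_s\rangle$ and $O':=\bigcup_i(O_i^+\cup O_i^-)$. Every non-trivial element of $B$ maps the complement of $O'$ into $O'$.

If $n\in S$, then $\Gamma_n=\langle H_n,B\rangle$ contains $u_i$, $v_i$ and $b_i$. Hence it contains every $\gamma_i$, and $\Gamma_n=\Gamma$.

Suppose that $n\notin S$. By (\ref{moves}), every non-empty alternating product of non-trivial elements of $H_n$ and $B$ maps $O_0$ into $O'$ or into $\HH^d\smallsetminus O$. Thus $O_0$ embeds in $\HH^d/\Gamma_n$. This quotient has infinite volume, so $\Gamma_n$ has infinite index in $\Gamma$. By Lemma \ref{permutation}, this proves (1) and (2).

Finally, since $\langle N,B\rangle=\Gamma$, we have $a^nNa^{-n}\subset H$ if and only if $n\in S$. As $N$ is finitely generated, a solution to the membership problem for $H$ would decide $S$. This proves (3).
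\end{proof}

\subsection{Undecidability of detecting epimorphisms onto a hyperbolic group}

We combine the Rips construction with an argument of Platonov--Tavgen \cite{PT}, in the following form; see \cite[\S5]{BG}. Let $1\rightarrow N\rightarrow P\rightarrow Q\rightarrow1$ be an exact sequence of finitely generated groups, where $Q$ is finitely presented, has no non-trivial finite quotients and satisfies $H_2(Q,\ZZ)=0$. Then the inclusion of $N$ induces an isomorphism $\widehat N\cong\widehat P$ of profinite completions.

\begin{proof}[Proof of Theorem \ref{target}]
Apply the Adian--Rabin construction \cite[Lem.~3.6]{Miller} to a torsion-free finitely presented group with unsolvable word problem \cite{CM}. This gives a recursive sequence of finite presentations $T_n=\langle x_1,\ldots,x_r\mid\Sigma_n\rangle$ for which $\{n:T_n=\{1\}\}$ is recursively enumerable but not recursive. Each non-trivial $T_n$ is an amalgam of torsion-free groups, hence is torsion-free.

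Higman's group \cite{Higman} has no non-trivial finite quotients and is normally generated by an element of infinite order. It is perfect and has a balanced presentation, so its second homology vanishes. Let $A$ be the free product of $r$ copies of it, and identify $x_i$ with such a normal generator in the $i$-th copy. Let $L_n$ be the normal closure of $\Sigma_n$ in $A$. The group $A/L_n$ is obtained from $T_n$ by amalgamating a copy of Higman's group along each non-trivial $\langle x_i\rangle$. Hence $L_n=A$ if and only if $T_n$ is trivial.

Put $Q:=A\times A$. Let $Q_n\subset Q$ be generated by the diagonal and its conjugates by the elements $(\sigma,1)$, $\sigma\in\Sigma_n$. This is the fibre product of two copies of $A$ over $A/[L_n,A]$. As $A$ is perfect, $Q_n=Q$ if and only if $T_n$ is trivial. By its definition, $Q_n$ is a quotient of a free product $F_n$ of finitely many copies of $A$.

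The Rips construction \cite{Rips} gives an exact sequence $1\rightarrow N\rightarrow P\rightarrow Q\rightarrow1$, where $P$ is a torsion-free $C'(\frac16)$ group and $N=\langle x,y\rangle$. The group $Q$ has no non-trivial finite quotients and $H_2(Q,\ZZ)=0$, so $\widehat N\cong\widehat P$. The group $P$ is linear over $\ZZ$ \cite{Wise,Agol}. It is freely indecomposable, since it has a non-trivial finitely generated normal subgroup of infinite index. By \cite{Sela}, it is therefore not isomorphic to any of its proper subgroups.

By linearity and the Hilbert basis theorem, there is a finite set $\mathcal R$ of relations of $N$ such that every homomorphism $\langle x,y\mid\mathcal R\rangle\rightarrow P$ factors through $N$. For each generator $z$ of $F_n$, choose a lift to $P$ of its image in $Q$. Let $W_n$ be the group generated by $x,y$ and the letters $z$, subject to $\mathcal R$ and to the following relations. Each word $z^{\pm1}xz^{\mp1}$, each word $z^{\pm1}yz^{\mp1}$ and each relator of $F_n$ is set equal to a word in $x,y$ with the same value in $P$. These words can be found by enumeration, so $(W_n)_{n\in\NN}$ is a recursive sequence of finite presentations.

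The natural map $\theta:W_n\rightarrow P$ has as its image the preimage $P_n$ of $Q_n$. The subgroup $N':=\langle x,y\rangle$ of $W_n$ is normal, and $W_n/N'\cong F_n$.

\begin{claim}\label{epi}
The group $W_n$ maps onto $P$ if and only if $Q_n=Q$.
\end{claim}

\begin{proof}[Proof of Claim \ref{epi}]
If $Q_n=Q$, then $\theta$ is onto. Conversely, let $\phi:W_n\rightarrow P$ be onto. By the choice of $\mathcal R$, we have $\phi|_{N'}=\psi\circ\theta|_{N'}$ for some $\psi:N\rightarrow P$. The group $P/\psi(N)$ is a quotient of $F_n$, so it has no non-trivial finite quotients. Hence $\widehat\psi:\widehat N\rightarrow\widehat P$ is onto. An epimorphism between isomorphic finitely generated profinite groups is injective, and $N$ is residually finite. Thus $\psi$ is injective.

Non-trivial normal subgroups of $P$ have trivial centralizer. For $g\in W_n$, it follows that
$$\phi(g)=1\iff\phi([g,N'])=\{1\}\iff\theta([g,N'])=\{1\}\iff\theta(g)=1.$$
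Therefore $P_n\cong P$. This forces $P_n=P$, and hence $Q_n=Q$.
\end{proof}

Being linear over $\ZZ$, the group $P$ is virtually residually solvable. By \cite[Prop.~2.1]{Tsouvalas}, one can compute from $W_n$ a torsion-free $C'(\frac16)$ group $\Delta_n$ and an epimorphism $\Delta_n\rightarrow W_n$ through which every homomorphism $\Delta_n\rightarrow P$ factors. By Claim \ref{epi}, $\Delta_n$ maps onto $P$ exactly when $T_n$ is trivial.
\end{proof}

\end{document}
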